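\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\splin}{\mathrm{SL}_2(\mathbb{R})}
\DeclareMathOperator{\Cliff}{Cliff}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\dv}{div}

\title{The Rank of the Period Map on Teichm\"uller Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

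\begin{document}
\maketitle

\begin{abstract}
We prove that along every Teichm\"uller curve generated by a translation surface of genus $g$, the derivative of the period matrix has generic rank at least $3(g-7)/10$. Shimura-Teichm\"uller curves are the case of rank one. The same bound holds for the number of positive Kontsevich-Zorich exponents of every affine invariant submanifold in every stratum. This improves the bound $g/6$ of Eskin, Kontsevich and Zorich. The coefficient of $g$ cannot exceed $1/3$, and we reach $1/3$ under a condition on a single cusp.

When the rank is small, the family of curves carries a foliation with few tangencies to the fibers. The main new step is to count these tangencies at a cusp.
\end{abstract}

\tableofcontents

\section{Introduction}

A Teichm\"uller curve generated by a translation surface is a Shimura curve exactly when the derivative of the period matrix has rank one along it. Equivalently, only one of its Kontsevich-Zorich exponents $1=\lambda_1\geq\cdots\geq\lambda_g\geq0$ is positive. M\"oller \cite{Mo} classified these curves outside of genus five, and Aulicino and Norton \cite{AN} proved that there are none in genus five. Thus the rank is at least two whenever $g\geq5$. In this paper, we bound the genus for every value of the rank.

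The closest earlier result is due to Eskin, Kontsevich and Zorich \cite[\S2]{EKZ}. They deduced from their formula for the sum of the exponents that for $g\geq7$, at least
$$\left\lfloor\frac{g(g-1)}{6g-3}\right\rfloor+1=\left\lceil\frac g6\right\rceil$$
exponents are positive. The same proportion appears in Xiao's bound for the fixed part of a family of Jacobians \cite{Xi}. In the other direction, there are square-tiled cyclic covers with only about $g/3$ positive exponents, as computed by Matheus in the appendix to \cite{Fo}. We close four fifths of the gap between $1/6$ and $1/3$.

\begin{theorem}
\label{MainThm}
Along a Teichm\"uller curve generated by a translation surface of genus $g\geq5$, the generic rank of the derivative of the period matrix is at least
$$\max\left\{2,\ \frac{3(g-7)}{10}\right\}.$$
\end{theorem}

The proof uses only one cusp of the curve. Combined with results of \cite{SW}, \cite{Wr} and \cite{Fi}, it therefore applies to all orbit closures.

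\begin{theorem}
\label{ExpThm}
Every affine invariant submanifold of a stratum of translation surfaces of genus $g\geq5$ has at least $\max\{2,\,3(g-7)/10\}$ strictly positive Kontsevich-Zorich exponents, counted with multiplicity.
\end{theorem}

In both theorems the bound $2$ is quoted from \cite{Mo,AN}, and the linear bound is what we prove. It is stronger than the bound of \cite{EKZ} for all $g\geq21$. We expect that $3/10$ can be replaced by $1/3$. We have not proven this in general, but it holds as soon as one cusp has no small part.

\begin{theorem}
\label{SharpThm}
Let $(X_0,\omega_0)$ be a horizontally periodic surface of genus $g\geq2$ whose horizontal cylinders have commensurable moduli. Assume that each connected component of the union of the horizontal saddle connections contains zeros of total order at least $(2g-2)/3$. Then the derivative of the period matrix has generic rank at least $g/3-2$ along the Teichm\"uller disc of $(X_0,\omega_0)$, and every affine invariant submanifold containing $(X_0,\omega_0)$ has at least $g/3-2$ positive exponents.
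\end{theorem}

For every $g\equiv4 \pmod 6$ there is a surface satisfying this assumption for which both numbers are at most $(g-1)/3$. See Example \ref{CyclicEx}.

We study the restriction $\cE$ of the cotangent bundle of the total space of the family to a generic fiber. If $\cE$ is semistable, then a dimension count shows that the rank is at least $g/3-1$ (Section \ref{SemistableSect}). Otherwise, its destabilizing subbundle defines a foliation, which is tangent to the fiber along a divisor $Z$, and the rank is at least the Clifford index of $Z$. This last estimate is known \cite{Gi,BGN}, and line subbundles of $\cE$ were used to study deformations of small rank in \cite{CFP}. For an arbitrary family of curves it gives nothing, because $Z$ can be small and the rank can equal one in every genus, cf.\ \cite{GT}.

The key ingredient is that $\deg Z\geq(g-1)/2$ along a Teichm\"uller disc with a cusp (Section \ref{CuspSect}). To prove it, we differentiate the flat coordinate along the leaves. Near the cusp, the zeros of the Abelian differential on each part force zeros of either the first or the second derivative, while the poles of both are controlled by $Z$. The second derivative is an analogue of the inflection divisor of a foliation of the projective plane \cite{Pe}. In Section \ref{UnstableSect}, Castelnuovo's method converts the bound on $\deg Z$ into a bound on the rank. The theorems are deduced in Section \ref{AffineSect}.

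\section{Definitions and Previous Results}
\label{PrelimSect}

\subsection{Geometry of Flat Surfaces}

\noindent\textbf{Parabolic Surfaces}: We call a translation surface $(X_0,\omega_0)$ of genus $g\geq2$ \emph{parabolic} if it is horizontally periodic and the moduli of its horizontal cylinders are commensurable. Every Teichm\"uller curve is generated by such a surface \cite{Ve}. Write $\omega_0=dx+i\,dy$. The \emph{Teichm\"uller disc} is the family of Riemann surfaces $X_\tau$, $\operatorname{Im}\tau>0$, on which $\omega=dx+\tau\,dy$ is holomorphic. A parabolic surface is fixed until Section \ref{AffineSect}.

\medskip
\noindent\textbf{Plumbing Coordinates}: Let $G\subset X_0$ be the union of the horizontal saddle connections and the middle circles of the horizontal cylinders. From now on, a cylinder means a component of $X_0\setminus G$. Attaching half-infinite cylinders to a component of $G$ and filling in the punctures gives a compact Riemann surface $Y_v$, which we call a \emph{part}. It carries a differential $\omega_v$ that has simple poles at the punctures and is holomorphic elsewhere. The parts coming from middle circles are spheres with no zeros.

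A cylinder of height $h$ and circumference $\ell$ joins two punctures $e$ and $e'$. The flat coordinates based at its bottom and at its top satisfy
\begin{equation}
\label{FlatGluing}
z_e=z_{e'}+h\tau+\text{constant}.
\end{equation}
In the local coordinates $u_e=\exp(2\pi iz_e/\ell)$ and $u_{e'}=\exp(-2\pi iz_{e'}/\ell)$, this says that $u_eu_{e'}$ is a constant multiple of $\exp(2\pi i\tau h/\ell)$. By commensurability, all of these exponentials are positive integral powers of $q=\exp(2\pi i\tau/T)$ for a suitable $T>0$, cf.\ \cite[Lem.~2.1]{AN}. We obtain a projective family $\cX$ over a small disc in the $q$-plane, whose central fiber is the nodal union of the parts. Away from the nodes, $\cX$ is the product of the disc with open subsets of the $Y_v$, and $\omega=\omega_v$ there. In particular, the zeros of $\omega$ do not move.

\medskip
\noindent\textbf{The Generic Fiber}: Let $\bF$ be the field of convergent Puiseux series in $q$, with the derivation $\partial=d/d\tau$. It is uncountable and algebraically closed. The generic fiber of $\cX$ is a smooth projective curve $X$ over $\bF$, with canonical bundle $K$. Any finite collection of algebraic objects on $X$ extends meromorphically to $\cX$ after replacing $T$ by a multiple and shrinking the disc. We do this without comment.

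\medskip
\noindent\textbf{Derivative of the Period Matrix}: Every smooth projective curve $C$ over $\bF$ is the generic fiber of a family over a punctured disc. Let $\cE_C$ be the restriction to $C$ of the cotangent bundle of the total space. Algebraically, it is dual to the sheaf of derivations of $\cO_C$ that restrict on $\bF$ to a multiple of $\partial$. The extension
$$0\to\cO_C\,d\tau\to\cE_C\to K_C\to0$$
represents the Kodaira-Spencer class, and its connecting map $H^0(K_C)\to H^1(\cO_C)$ is the derivative of the period matrix. Denote the rank of this map by $\rho_C$. If $C$ has genus $\gamma$, then
\begin{equation}
\label{SectionsEq}
h^0(\cE_C)=\gamma+1-\rho_C.
\end{equation}
We write $\cE=\cE_X$ and $\rho=\rho_X$. Thus $\rho$ is the generic rank of the derivative of the period matrix along the Teichm\"uller disc.

\medskip
\noindent\textbf{Foliations}: A line subbundle $N\subset\cE_C$ other than $\cO_C\,d\tau$ annihilates a unique derivation $D$ of the function field $\bF(C)$ extending $\partial$. Geometrically, $D$ is a meromorphic vector field on the total space that lifts $d/d\tau$. Its \emph{polar divisor} $Z$ has multiplicity $\max\{0,-\ord_pDt\}$ at $p\in C$, where $t$ is a local parameter. Evaluation on $D$ gives
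$$0\to N\to\cE_C\to\cO_C(Z)\to0,\qquad N\cong K_C(-Z).$$
Let $V\subset H^0(Z)$ be the image of $H^0(\cE_C)$. Then $h^0(\cE_C)=h^0(N)+\dim V$, so \eqref{SectionsEq} and Riemann-Roch give
\begin{equation}
\label{RankFormula}
\rho_C=\deg Z+2-h^0(Z)-\dim V\geq\Cliff Z.
\end{equation}
Here $\Cliff Z=\deg Z-2(h^0(Z)-1)$ is the \emph{Clifford index}. We regard $H^0(Z)$ as a space of rational functions.

\subsection{Results on Linear Series}

Let $C$ be a smooth projective curve of genus $\gamma$ over $\bF$. The first lemma is Castelnuovo's estimate, which follows from the uniform position theorem \cite[Ch.~III, \S\S1--2]{ACGH}. We write $a_+=\max\{a,0\}$.

\begin{lemma}[Castelnuovo]
\label{CastLem}
Let $|\Gamma|$ be a base point free series of degree $n$ and dimension $k\geq1$ that maps $C$ birationally onto its image. For a non-zero space $U$ of sections of a line bundle, let $c(U)$ be the dimension of its restriction to a general member of $|\Gamma|$. Then $c(UU')\geq\min\{n,\,c(U)+c(U')-1\}$. Moreover, for $j\geq1$,
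$$h^0(j\Gamma)-h^0((j-1)\Gamma)\geq\min\{n,\,j(k-1)+1\},$$
and
$$\gamma\leq\sum_{j\geq1}\bigl(n-1-j(k-1)\bigr)_+.$$
\end{lemma}

The second lemma is the tangent space estimate underlying Martens' theorem \cite[Ch.~IV, \S\S4--5]{ACGH}. Let $\mu_\Gamma:H^0(\Gamma)\otimes H^0(K_C-\Gamma)\to H^0(K_C)$ be multiplication.

\begin{lemma}
\label{MartensLem}
The locus of effective divisors of degree $n$ with $h^0=k+1$ has dimension at most $k+\gamma-\rk\mu_\Gamma$ at $\Gamma$. If $\Gamma$ is special, this number is at most $n-k$.
\end{lemma}

\section{The Semistable Case}
\label{SemistableSect}

In this section we assume that $\cE$ is semistable, i.e.\ its line subbundles have degree at most $g-1$. No flat geometry is needed here. We begin by disposing of double covers of curves of small genus.

\begin{lemma}
\label{SmallQuotLem}
If $X$ has an involution whose quotient has genus $\gamma\leq\rho/2$, then $g\leq3\rho+1$.
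\end{lemma}

\begin{proof}
The involution acts on $\cE$ and fixes $d\tau$. The anti-invariant part of $H^0(K)$ has dimension $g-\gamma$. Therefore, the anti-invariant part $U$ of $H^0(\cE)$ has dimension at least $g-\gamma-\rho$.

Suppose that $s_1\wedge s_2\neq0$ for some $s_1,s_2\in U$. Then $s\mapsto(s\wedge s_1,s\wedge s_2)$ embeds $U$ in the sum of two copies of the invariant part of $H^0(K)$. Hence, $g-\gamma-\rho\leq2\gamma$, and $g\leq5\rho/2$.

Otherwise, $U$ consists of sections of one line subbundle. Its degree is at most $g-1$, so $\dim U\leq(g+1)/2$ by Clifford's theorem. Hence, $g-1\leq2\gamma+2\rho\leq3\rho$.
\end{proof}

The birational case of the next lemma is an estimate due to Accola, Griffiths and Harris. We include its proof.

\begin{lemma}
\label{DimLem}
Assume that $X$ has no involution whose quotient has genus at most $\rho/2$. For each $n\leq g-1$, the locus of effective divisors of degree $n$ and Clifford index at most $\rho$ has dimension at most $\rho+1$.
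\end{lemma}

\begin{proof}
A base point adds one to the Clifford index and at most one to the dimension. Thus it suffices to prove the following: if $k\geq1$, $n\leq g-1$ and $n-2k\leq\rho$, then the base point free divisors $\Gamma$ of degree $n$ with $h^0(\Gamma)=k+1$ form a locus of dimension at most $n-2k+1$. Since $\bF$ is uncountable, we may split this locus into countably many pieces.

Let $\pi:X\to C$ be the map given by $|\Gamma|$ onto the normalization of its image. Let $\nu$ be its degree and $\gamma$ the genus of $C$. Then $\Gamma=\pi^*\Gamma'$, where $\Gamma'$ has degree $n'=n/\nu\geq k$ and $h^0(\Gamma')=k+1$.

Suppose $\nu=1$. We have $h^0(K-\Gamma)=g-n+k\geq k+1$. In the notation of Lemma \ref{CastLem}, $c(H^0(\Gamma))=k$, and we claim that $c(H^0(K-\Gamma))\geq k$. If $K-2\Gamma$ has no sections, then the restriction is injective. Otherwise, $H^0(K-\Gamma)$ contains the product of $H^0(\Gamma)$ with a fixed non-zero section. This proves the claim. Since $n\geq2k$ by Clifford's theorem, the image of $\mu_\Gamma$ restricts to a space of dimension at least $2k-1$ on a general member of $|\Gamma|$. The kernel of this restriction contains a copy of $H^0(K-\Gamma)$. Hence, $\rk\mu_\Gamma\geq g-n+3k-1$, and Lemma \ref{MartensLem} gives the bound $n-2k+1$.

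Suppose $\nu\geq3$ and $\gamma=0$. Then $\Gamma\in|kP|$ for a complete pencil $P$ of degree $\nu$. By Lemma \ref{MartensLem}, such pencils depend on at most $\nu-2$ parameters. The dimension is at most $k+\nu-2\leq(\nu-2)k+1=n-2k+1$.

Suppose $\nu\geq3$ and $\gamma\geq1$. There are countably many such maps up to isomorphism of the target. For $\gamma\geq2$ this follows from de Franchis' theorem, and for $\gamma=1$ from the countability of the quotients of the Jacobian. For each map the dimension is at most $n'\leq n-2k$.

Finally, suppose $\nu=2$. There are finitely many involutions. If $\Gamma'$ were non-special, then $2\gamma=2(n'-k)=n-2k\leq\rho$, contrary to the assumption. Thus $\Gamma'$ is special, and Lemma \ref{MartensLem} on $C$ bounds the dimension by $n'-k\leq n-2k$.
\end{proof}

\begin{proposition}
\label{SemistableProp}
If $\cE$ is semistable, then $g\leq3\rho+3$.
\end{proposition}

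\begin{proof}
By contradiction, assume $g\geq3\rho+4$. Then $h^0(\cE)>2(\rho+2)$ by \eqref{SectionsEq}. Therefore, every effective divisor of degree $\rho+2$ is contained in the zero divisor $\Gamma$ of a non-zero section of $\cE$. Such a section spans a subbundle $\cO(\Gamma)$, so $\deg\Gamma\leq g-1$ and
$$g+1-\rho=h^0(\cE)\leq h^0(\Gamma)+h^0(K-\Gamma)=g+1-\Cliff\Gamma.$$
A divisor has only finitely many effective subdivisors. Hence, for some $n\leq g-1$, the effective divisors of degree $n$ and Clifford index at most $\rho$ form a locus of dimension at least $\rho+2$. This contradicts Lemma \ref{DimLem}, whose assumption holds by Lemma \ref{SmallQuotLem}.
\end{proof}

\section{The Foliation at a Cusp}
\label{CuspSect}

In this section and the next, we assume that $\cE$ has a line subbundle $N$ of degree at least $g$. It is unique because the degrees of two distinct line subbundles sum to at most $2g-2$. Let $D$ be the corresponding derivation and $Z$ its polar divisor, and put
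$$d=\deg Z=2g-2-\deg N\leq g-2.$$
By uniqueness, $D$ commutes with every automorphism of $X$ over $\bF$. Our goal is a lower bound for $d$.

\subsection{Setup}

Double covers will require a slightly stronger bound than other curves. Accordingly, let $R$ be either the empty set or the set of those fixed points of an involution $\iota$ of $X$ that do not lie in $Z$.

\begin{lemma}
\label{FixedPtLem}
Each point of $R$ is a constant point of a part, distinct from the punctures, and $D$ is tangent to the corresponding section of $\cX$.
\end{lemma}

\begin{proof}
The involution acts on the family, so it fixes the Kodaira-Spencer class of $X_\tau$. This class is represented by a non-zero multiple of the Beltrami differential $\bar\omega/\omega$. Therefore,
$$\int_{X_\tau}\iota^*(\omega^2)\,\frac{\bar\omega}{\omega}=\int_{X_\tau}|\omega^2|=\int_{X_\tau}|\iota^*(\omega^2)|,$$
which forces $\iota^*\omega=\pm\omega$. Thus $\iota$ is one of the finitely many affine automorphisms with derivative $\pm\mathrm{Id}$, and by continuity it does not depend on $\tau$. Its fixed points lie on horizontal saddle connections or on middle circles, i.e.\ on $G$. This proves the first claim.

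At a point of $R$, choose a local parameter with $\iota^*t=-t$. Then $Dt$ is regular and anti-invariant, so it vanishes at that point.
\end{proof}

On the product region of a part $Y_v$, write $D=\partial_\tau+c_v$, where $c_v$ is a meromorphic vector field along the fibers. Define
$$m_v=\omega_v(c_v).$$
Thus $m_v=Dz$, where $z$ is a local primitive of $\omega_v$ that is independent of $\tau$. Near a puncture $e$, the function $m_v$ is a constant multiple of $Du_e/u_e$. Hence, it extends meromorphically to a neighborhood of the node in $\cX$. By \eqref{FlatGluing}, the extensions from the two ends of a cylinder differ by the constant $h$.

The $m_v$ are therefore branches of one multi-valued meromorphic function $m$, whose poles are bounded by $Z$. Its additive periods are the $\tau$-derivatives of the periods of $\omega$, which are the periods of $dy$. In particular, no $m_v$ vanishes identically. By Lemma \ref{FixedPtLem}, on the product region of $Y_v$ we have
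\begin{equation}
\label{DivM}
\dv(m_v)\geq\dv(\omega)+R-Z.
\end{equation}

The second derivative $A=Dm$ is single-valued. At a point of multiplicity $j\geq1$ in $Z$, the function $m$ has a pole of order at most $j$, and $D$ raises the order of a pole by at most $j+1$. Since $2j+1\leq3j$, we get
\begin{equation}
\label{DivA}
A|_{X_\tau}\in H^0(X_\tau,3Z)
\end{equation}
for all small $q\neq0$.

Away from finitely many points of $Y_v$, there is an expansion
\begin{equation}
\label{Expansion}
m_v=q^{\varphi_v}\bigl(f_v+O(q)\bigr),
\end{equation}
where $\varphi_v$ is an integer and $f_v$ is a non-zero meromorphic function on the compact surface $Y_v$.

\begin{definition}
A part $Y_v$ is \emph{slow} if $\varphi_v>0$, and \emph{fast} if $\varphi_v\leq0$. The \emph{weight} $w(p)$ of a point $p\in Y_v$ that is not a puncture is its multiplicity in $\dv(\omega_v)+R$. The weight $w_v$ of the part is the sum of the weights of its points.
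\end{definition}

Observe that $\sum_vw_v=2g-2+|R|$.

\subsection{Bound on Tangencies}

\begin{theorem}
\label{CuspThm}
The slow parts have total weight at most $3d$, and the fast parts have total weight at most $d$.
\end{theorem}

\begin{proof}
For a point $p$ of the central fiber, let $Z(p)$ be the number of points of $Z$, with multiplicity, that converge to $p$ as $q\to0$. Thus $\sum_pZ(p)=d$.

Let $p\in Y_v$ be a point that is not a puncture, and let $\Delta_p$ be a sufficiently small disc around it, so that \eqref{Expansion} holds near its boundary. By the argument principle, for small $q$ the number of zeros minus the number of poles of $m_v$ in $\Delta_p$ equals $\ord_pf_v$. Hence, \eqref{DivM} implies
\begin{equation}
\label{LocalOrder}
\ord_pf_v\geq w(p)-Z(p).
\end{equation}

\medskip
\noindent\emph{Slow parts.} If $\varphi_v>0$, then $c_v=m_v/\omega_v$ is $O(q)$ near $\partial\Delta_p$. There we have
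$$A=\partial_\tau m_v+c_v(m_v)=q^{\varphi_v}\left(\frac{2\pi i\varphi_v}{T}f_v+O(q)\right).$$
In particular, if a slow part exists, then $A$ does not vanish identically on $X_\tau$. By \eqref{DivA}, the divisor $\dv(A)+3Z$ is then effective of degree $3d$. By the argument principle and \eqref{LocalOrder}, its degree in $\Delta_p$ is
$$\ord_pf_v+3Z(p)\geq w(p).$$
Summing over the points of positive weight on the slow parts proves the first claim.

\medskip
\noindent\emph{Fast parts.} Consider a node $p$ with punctures $e$ and $e'$, and the annulus $\{|u_e|\leq\varepsilon,\ |u_{e'}|\leq\varepsilon\}$ in $X_\tau$. Fix a branch of $m$ on the annulus and a generic constant $\kappa\in\bC$. Take $\varepsilon$ small, and then $q$ small. Let $o_e$ be the winding number of $m-\kappa$ along the circle $|u_e|=\varepsilon$, oriented counterclockwise in $u_e$, and define $o_{e'}$ likewise. The number of zeros minus the number of poles of $m-\kappa$ in the annulus is $o_e+o_{e'}$. Hence,
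\begin{equation}
\label{AnnulusEq}
-o_e-o_{e'}\leq Z(p).
\end{equation}
If $e$ lies on $Y_v$, then along its circle $m-\kappa$ differs from $m_v$ by a generic constant. Thus \eqref{Expansion} gives
$$o_e=\begin{cases}0&\text{if }\varphi_v>0,\\ \min\{0,\ord_ef_v\}&\text{if }\varphi_v=0,\\ \ord_ef_v&\text{if }\varphi_v<0.\end{cases}$$
In particular, $o_e=0$ on slow parts and $o_e\leq\ord_ef_v$ on fast parts.

The divisor of $f_v$ has degree zero. Summing \eqref{LocalOrder} over the points of a fast part other than the punctures, we get
$$w_v-\sum_{p}Z(p)\leq-\sum_{e\in Y_v}\ord_ef_v\leq-\sum_{e\in Y_v}o_e.$$
Now sum over all fast parts. The punctures of the slow parts can be added to the right-hand side without changing it. By \eqref{AnnulusEq}, the result is at most the sum of $Z(p)$ over the nodes. Therefore, the total weight of the fast parts is at most $\sum_pZ(p)=d$.
\end{proof}

\begin{corollary}
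\label{DegreeCor}
We have $4d\geq2g-2+|R|$. Under the assumption of Theorem \ref{SharpThm}, we also have $3d\geq2g-2$.
\end{corollary}

\begin{proof}
The first claim is the sum of the two bounds in Theorem \ref{CuspThm}. For the second, take $R$ empty. If some part containing a zero is fast, then $d\geq(2g-2)/3$ by the assumption. Otherwise, the slow parts have total weight $2g-2$.
\end{proof}

\section{The Unstable Case}
\label{UnstableSect}

We keep the notation of Section \ref{CuspSect} and prove the following.

\begin{proposition}
\label{UnstableProp}
If $\cE$ is not semistable, then $g\leq3\rho+4$ or $g+d\leq5\rho+10$.
\end{proposition}

When $|Z|$ is birational, this will follow directly from Castelnuovo's estimate. When it factors through a covering, the Clifford index may be too small, and we use the derivation $D$ instead.

\subsection{Coverings}

Let $\pi:X\to C$ be a map of degree $\nu\geq2$ to a curve of genus $\gamma$, and assume that $H^0(Z)\subset\bF(C)$. We say that $D$ \emph{descends} if it preserves $\bF(C)$. In that case, let $Z_C$ be its polar divisor on $C$, and let $d_C=\deg Z_C$.

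\begin{lemma}
\label{DescentExistsLem}
If $\nu=2$, or if $\gamma\geq1$ and $h^0(Z)\geq2$, then $D$ descends.
\end{lemma}

\begin{proof}
The first case holds because $D$ commutes with the covering involution.

In the second case, let $Z'$ be the largest divisor on $C$ with $\pi^*Z'\leq Z$, and let $Q=\pi_*\cO_X(Z)/\cO_C(Z')$. The sheaf $Q$ is torsion free. Since $H^0(Z')=H^0(Z)$, the effective divisor $Z'$ is non-zero and $H^0(Q)$ injects into $H^1(Z')$. Since $K_C$ has no base points, $h^0(Q)\leq h^0(K_C-Z')<\gamma$. Hence, every map $K_C\to Q$ is zero.

On the other hand, pullback followed by evaluation on $D$ is a map $\cE_C\to\pi_*\cO_X(Z)$ that sends $d\tau$ to $1$. It induces a map $K_C\to Q$. The vanishing of this map says that $Df\in\bF(C)$ for every $f\in\bF(C)$.
\end{proof}

\begin{lemma}
\label{DescentRankLem}
If $D$ descends, then
$$Z=\pi^*Z_C+\sum_{p\in Z}(e_p-1)p,$$
where $e_p$ is the ramification index and the sum is over the support of $Z$. Moreover, $H^0(Z)=H^0(Z_C)$ and $\rho=d-d_C+\rho_C$. In particular, $\rho\geq(1-1/\nu)d$.
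\end{lemma}

\begin{proof}
Let $t$ and $t'=ut^{e_p}$ be local parameters at $p$ and $\pi(p)$, where $u$ is a unit. Let $j$ and $j'$ be the multiplicities of $Z$ and $Z_C$ at these points. We have
$$\frac{Dt'}{t'}=e_p\frac{Dt}{t}+\frac{Du}{u},$$
and the last term has a pole of order at most $j$. If $Dt/t$ is regular, then so is $Dt'/t'$, and $j=j'=0$. Otherwise, comparing the orders of the poles gives $j+1=e_p(j'+1)$. This proves the formula for $Z$. It also shows that a function on $C$ has poles bounded by $Z_C$ if and only if its pullback has poles bounded by $Z$. Thus $H^0(Z)=H^0(Z_C)$.

Pullback and trace of holomorphic $1$-forms on the total spaces give maps between $H^0(\cE_C)$ and $H^0(\cE)$. Since $D$ descends, both commute with evaluation on $D$. Hence, the space $V$ in \eqref{RankFormula} is the same for $X$ and for $C$, and $\rho-d=\rho_C-d_C$. The last claim follows from $d\geq\nu d_C$.
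\end{proof}

\begin{lemma}
\label{DoubleLem}
If $\nu=2$ and $\gamma\leq d_C+\rho_C+3$, then $g\leq3\rho+3$.
\end{lemma}

\begin{proof}
Let $d_0$ be the number of ramification points in $Z$, and let $R$ be the set of the others. By Lemma \ref{DescentRankLem}, $d=2d_C+d_0$ and $\rho=d_C+d_0+\rho_C$. By Riemann-Hurwitz, $|R|=2g+2-4\gamma-d_0$. Corollary \ref{DegreeCor} now reads $8d_C+4d_0\geq4g-4\gamma-d_0$. Therefore,
$$g\leq2d_C+\tfrac54d_0+\gamma\leq3d_C+\tfrac54d_0+\rho_C+3\leq3\rho+3.$$
\end{proof}

\subsection{Enumeration of the Cases}

\begin{proof}[Proof of Proposition \ref{UnstableProp}]
Let $k=h^0(Z)-1$, so that $\rho\geq d-2k$ by \eqref{RankFormula}. By Corollary \ref{DegreeCor}, $4d\geq2g-2$. It follows that each of the following conditions implies $g+d\leq5\rho+10$.
\begin{itemize}
\item[(a)] $\rho\geq3d/5$. Indeed, then $g+d\leq3d+1\leq5\rho+1$.
\item[(b)] $h^0(4Z)\geq10k-8$. Indeed, $h^0(K-4Z)\leq1$, so $h^0(4Z)\leq4d+2-g$ by Riemann-Roch. Hence, $g+d\leq5(d-2k)+10$.
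\end{itemize}

If $k=0$, then (a) holds. Assume $k\geq1$. Let $\pi:X\to C$ correspond to the subfield generated by $H^0(Z)$. Let $\nu$ be its degree and $\gamma$ the genus of $C$. Let $Z_1$ be the polar divisor on $C$ of a general element of $H^0(Z)$, and let $n=\deg Z_1\geq k$. Then $Z=\pi^*Z_1+B$ with $B$ effective, and $|Z_1|$ is base point free and birational of dimension $k$.

If $n\geq4k-3$, then Lemma \ref{CastLem} gives
$$h^0(4Z)\geq h^0(4Z_1)\geq1+\sum_{j=1}^4\bigl(j(k-1)+1\bigr)=10k-5,$$
and (b) holds. Thus we may assume that $\alpha<4\beta$, where $\alpha=n-1$ and $\beta=k-1$. Lemma \ref{CastLem} then gives
\begin{equation}
\label{GenusC}
\gamma\leq(\alpha-\beta)+(\alpha-2\beta)_++(\alpha-3\beta)_+.
\end{equation}

\medskip
\noindent\underline{$\nu=1$}: If $\alpha<3\beta$, then \eqref{GenusC} gives $g\leq\alpha<d$, which is false. Hence,
$$g\leq3(\alpha-2\beta)=3(n-2k+1)\leq3\rho+3.$$

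\medskip
\noindent\underline{$\nu=2$}: The derivation descends, and $H^0(Z_C)=H^0(Z)$ implies $Z_1\leq Z_C$. By \eqref{RankFormula} on $C$, we have $\alpha-2\beta\leq d_C-2k+1\leq\rho_C+1$. Since $\alpha<4\beta$, the first and third terms of \eqref{GenusC} sum to at most $\alpha\leq d_C-1$. Hence, $\gamma\leq d_C+\rho_C$, and Lemma \ref{DoubleLem} applies.

\medskip
\noindent\underline{$\nu\geq5$}: We have $k\leq n\leq d/5$, so (a) holds.

\medskip
\noindent\underline{$\nu\in\{3,4\}$}: If $D$ descends, then $\rho\geq2d/3$ by Lemma \ref{DescentRankLem}, and (a) holds. Assume that it does not. Then $C=\bP^1$ by Lemma \ref{DescentExistsLem}, so $n=k$ and $d=\nu k+\deg B$. Choose a coordinate $x$ on $C$ whose polar divisor $F$ on $X$ is reduced and disjoint from $Z$. The function $Dx$ lies in $H^0(Z+2F)$ and not in $\bF(x)$. Let $P(x)$ be a polynomial of degree $k$ with zero divisor $Z_1$, and put
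$$y=P(x)\,Dx\in H^0\bigl((k+2)F+B\bigr).$$

If $\nu=3$, then $1,y,y^2$ are independent over $\bF(x)$. For large $L$, the space $H^0(LF+2B)$ contains the monomials $x^ly^i$ with $0\leq i\leq2$ and $0\leq l\leq L-i(k+2)$. By Riemann-Roch,
$$3L+2\deg B+1-g\geq3L-3k-3.$$
Since $\rho\geq k+\deg B$, we get $g\leq3k+2\deg B+4\leq3\rho+4$.

If $\nu=4$ and $\bF(x,y)=\bF(X)$, then the monomials $x^ly^i$ with $0\leq i\leq3$ and $0\leq l\leq4k-i(k+2)$ are independent elements of $H^0(4kF+4B)$. There are at least $10k-8$ of them. Since $4kF+4B$ is linearly equivalent to $4Z$, condition (b) holds.

In the remaining case, $\nu=4$ and $\bF(x,y)$ is the function field of a curve $C'$ of which $X$ is a double cover. The derivation descends to $C'$. The functions $x$ and $Dx$ generate $\bF(C')$, and their degrees on $C'$ are $2$ and at most $d_{C'}+4$. Therefore, $C'$ is birational to a curve in $\bP^1\times\bP^1$ of arithmetic genus at most $d_{C'}+3$. Lemma \ref{DoubleLem} applies to $X\to C'$ and completes the proof.
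\end{proof}

\section{Positive Exponents of Affine Submanifolds}
\label{AffineSect}

We first collect the results above.

\begin{theorem}
\label{DiscThm}
For every parabolic surface, $\rho\geq3(g-7)/10$. Under the assumption of Theorem \ref{SharpThm}, $\rho\geq g/3-2$.
\end{theorem}

\begin{proof}
Both bounds hold if $g\leq3\rho+4$. Otherwise, Propositions \ref{SemistableProp} and \ref{UnstableProp} show that $\cE$ is not semistable and that $g+d\leq5\rho+10$. By Corollary \ref{DegreeCor}, $2d\geq g-1$, so $3g-1\leq10\rho+20$. If moreover $3d\geq2g-2$, then $5g\leq15\rho+32$, so $g\leq3\rho+6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
The curve is generated by a parabolic surface, so Theorem \ref{DiscThm} gives the linear bound. If $\rho=1$, it is a Shimura-Teichm\"uller curve, and $g\leq4$ by \cite[Thm.~1.2]{AN}.
\end{proof}

By \cite{EM,EMM}, orbit closures and ergodic $\splin$-invariant probability measures correspond to \emph{affine invariant submanifolds}. These are locally finite unions of complex linear subspaces in period coordinates. The argument for the following lemma is taken from \cite{Wr}.

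\begin{lemma}
\label{ParabolicLem}
Every affine invariant submanifold $\cM$ contains a parabolic surface.
\end{lemma}

\begin{proof}
Every horocycle orbit closure contains a horizontally periodic surface \cite{SW}, so $\cM$ contains one. Let $W$ be the smallest real subspace defined over $\mathbb{Q}$ that contains the vector of moduli of its maximal horizontal cylinders. Measure the twist of each cylinder in units of its circumference. By Kronecker's theorem, twisting by any vector in $W$ gives a surface in the closure of the horocycle orbit, and therefore in $\cM$. By complex linearity, small imaginary multiples of these deformations remain in $\cM$ as well. They add small vectors of $W$ to the vector of moduli. Since the rational points are dense in $W$, the moduli can be made rational.
\end{proof}

The second fundamental form of the Hodge bundle at a translation surface is, up to a non-zero scalar, the derivative of the period matrix along its Teichm\"uller disc \cite{FMZ2}. We use the last assertion of \cite[Thm.~1.1]{Fi}.

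\begin{theorem}[Filip]
\label{FilipThm}
The number of strictly positive Kontsevich-Zorich exponents of an affine invariant submanifold is at least the generic rank of the second fundamental form on it.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{ExpThm} and \ref{SharpThm}]
Choose a parabolic surface in $\cM$. For Theorem \ref{ExpThm} use Lemma \ref{ParabolicLem}, and for Theorem \ref{SharpThm} use the given surface. Its Teichm\"uller disc lies in $\cM$. Rank is lower semicontinuous, so the generic rank on $\cM$ is at least the generic rank $\rho$ on this disc. Theorems \ref{DiscThm} and \ref{FilipThm} give the linear bounds. There are at least two positive exponents for $g\geq5$ by \cite[Thm.~1.3]{AN}.
\end{proof}

We conclude by checking the sharpness of Theorem \ref{SharpThm} on square-tiled cyclic covers \cite{FMZ1}.

\begin{example}
\label{CyclicEx}
Let $n$ be a positive multiple of six, and consider the Teichm\"uller curve
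$$y^n=x(x-1)(x-s),\qquad\omega=\frac{dx}{y^{n/2}}.$$
The genus is $g=n-2$, and $n=6$ is the Ornithorynque. The form $\omega$ vanishes to order $n/2-1$ over each of $0,1,s$, and to order $n/6-1$ at each of the three points over $\infty$. Its square is pulled back from a pillowcase. In a periodic direction, the pillowcase has two saddle connections. Each contains a point of total ramification, so each has connected preimage. The preimages carry zeros of total orders $n-2$ and $n-4$, and both numbers are at least $(2g-2)/3$. Thus the assumption of Theorem \ref{SharpThm} holds.

For $0<j<n$, the holomorphic forms $x^i\,dx/y^j$ span an eigenspace of the deck group of dimension $\lceil3j/n\rceil-1$. The corresponding flat eigenspace of $H^1$ is indefinite only for $n/3<j<2n/3$, where it has signature $(1,1)$. Definite eigenspaces contribute neither to the rank nor to the positive exponents. Hence, both numbers are at most $n/3-1=(g-1)/3$.
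\end{example}

\begin{remark}
It is tentatively suggested in \cite[\S2]{EKZ} that another family of cyclic covers has about $g/4$ positive exponents. Theorem \ref{ExpThm} excludes this when exponents are counted with multiplicity. For the covers $y^n=P(x)$ with $P$ square-free and both $n$ and $\deg P$ large, the signatures of the eigenspaces allow about $g/2$ positive exponents, in about $g/4$ equal pairs.
\end{remark}

\end{document}
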